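\documentclass[12pt]{article}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm2}{Theorem}
\newtheorem*{conj2}{Conjecture 1}

\newcommand{\G}{\mathbf{G}}
\renewcommand{\L}{\mathbf{L}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\Hc}{\mathrm{H}_c}
\newcommand{\Rg}{\mathrm{R}\Gamma}
\newcommand{\Rgc}{\mathrm{R}\Gamma_c}
\newcommand{\qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\sR}{{}^*\!R}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
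\newcommand{\cS}{\mathcal{S}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ord}{ord}
\newcommand{\head}[2]{\medskip\noindent\thesection.#1. \textbf{#2.}}

\begin{document}

\title{Craven's formula for parabolic Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, degree by degree, the unipotent cohomology of periodic parabolic Deligne--Lusztig varieties attached to the $d$-split Levi subgroups of a finite reductive group. The cohomology groups are mutually disjoint and the degrees are given by Craven's formula. This holds in every type, for every $d$ and for every unipotent block.
\end{abstract}

\section*{Introduction}

Let $\G$ be a connected reductive group over $\overline{\mathbb F}_p$ and let $F$ be the Frobenius endomorphism of an $\mathbb F_q$-structure. The unipotent characters of $G=\G^F$ fall into $\Phi_d$-blocks, labelled by the classes of $d$-cuspidal pairs \cite{BMM}. Brou\'e's abelian defect group conjecture suggests that each block is carried by the cohomology of one Deligne--Lusztig variety, with no character appearing in two degrees.

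The candidates were described by Brou\'e and Michel \cite{BM} for tori and by Digne and Michel \cite{DM3} in general. They are the parabolic varieties $\X(I,\mathbf bF)$ for which $(I,\mathbf b)$ is \emph{$d$-periodic}, meaning that $\mathbf bF(\mathbf b)\cdots F^{d-1}(\mathbf b)=\bpi/\bpi_I$, where $\bpi$ is the full twist. Craven \cite{Cr1,Cr2} predicted the degrees. If $\rho$ is a unipotent character whose generic degree $\Deg\rho$ has valuation $a_\rho$ and degree $A_\rho$, and if $\nu>0$, put
\[
C_\nu(\rho)=\nu(a_\rho+A_\rho)+\sideset{}{'}\sum_{0\le\alpha\le\nu}\ord_{e^{2\pi i\alpha}}\Deg\rho ,
\]
where the two end terms of the sum are halved. (Conventions differ on the term $\alpha=\nu$, which cancels in all the differences below.) Dudas \cite{Du} stated these predictions together as follows.

\begin{conj2}
Up to conjugation, every $d$-cuspidal pair $(\L,\chi)$ comes from a $d$-periodic element $(I,\mathbf b)$ with the following properties, where $\cF_\chi$ is the local system defined by $\chi$.
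\begin{itemize}
\item[\rm(i)] The $G$-modules $\mathrm H^i(\X(I,\mathbf bF),\cF_\chi)$ are mutually disjoint.
\item[\rm(ii)] A unipotent constituent $\rho$ of the $i$-th one belongs to the $\Phi_d$-block of $(\L,\chi)$, and $i=C_{1/d}(\rho)-C_{1/d}(\chi)$.
\end{itemize}
\end{conj2}

The first cases were obtained in \cite{Lu76,DMR,DM2}. For split groups of type $A$, Dudas \cite{Du} reduced the conjecture to the cohomology of $\X(\bpi)$. That cohomology was then computed in all types by Bonnaf\'e, Dudas and Rouquier \cite{BDR}, which settled split type $A$. Recently Eteve \cite{E4} proved disjointness in all types, even over $\overline{\mathbb Z}_\ell$, for a good root of $\bpi$ and for a non-extendable periodic element, that is, for a minimal $d$-split Levi subgroup. This leaves open the blocks attached to larger Levi subgroups, and the formula for the degrees. We settle both, and we allow any root of unity and any unipotent local system.

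\begin{thm2}
Let $\nu=k/d>0$ be in lowest terms. Up to conjugation, every $d$-split Levi subgroup $\L$ of $\G$ comes from a pair $(I,\mathbf b)$ with $\mathbf bF(\mathbf b)\cdots F^{d-1}(\mathbf b)=(\bpi/\bpi_I)^k$ such that, for all unipotent characters $\chi$ of $\L^F$ and $\rho$ of $G$,
\[
\big\langle\rho,\mathrm H^i(\X(I,\mathbf bF),\cF_\chi)\big\rangle=
\begin{cases}|\langle\rho,\mathrm R_\L^\G\chi\rangle|&\text{if } i=C_\nu(\rho)-C_\nu(\chi),\\0&\text{otherwise.}\end{cases}
\]
In particular, Conjecture 1 holds for every $(\G,F)$ and every $d\geq 1$.
\end{thm2}

Disjointness is proved in Section \ref{disj}. It starts from the two Bruhat inequalities used by Eteve \cite{E4} and adds an analysis inside the Levi subgroup.

For the degrees we compare different values of $\nu$. We filter the building of $\G$ by the angle between a point and its image under $F$; the analogous function on the reflection representation was used by He and Nie \cite{HN}. This produces a family of functors which starts at Alvis--Curtis duality and ends at the full twist. The family jumps only at the angles $2\pi\nu$ of periodic varieties, and each jump is expressed through their cohomology (Section \ref{build}). Both ends are known, and there is only one way for the jumps to fit between them (Section \ref{coh}). This determines the sum of the degrees of a character and of its dual. Their difference comes from Koszul duality (Section \ref{kos}).

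We work over $\qlb$ only, and Suzuki and Ree groups are not considered. We do not address the further expectation that the endomorphism algebras are cyclotomic Hecke algebras.

\section{Periodic parabolic varieties}

Fix an $F$-stable Borel pair, with Weyl group $(W,S)$ and $N$ positive roots. We identify $S$ with the simple roots. On the real cocharacter space $V$ we have $F=q\phi$, and we fix a scalar product invariant under $W$ and $\phi$. Let $V^+$ be the closed dominant chamber and $Q^+$ the cone spanned by $S$. For $x\in V^+$ put $J(x)=S\cap x^\perp$. Recall that $z\le z'$ in the Bruhat order implies $zx-z'x\in Q^+$. For $I\subset S$ we use the usual notation $W_I$, $w_I$, $N_I$ and $P_I=\L_IU_I$.

We write $\langle n\rangle=[n](n/2)$. Weights refer to a sufficiently divisible power of $F$.

\head{1}{Unipotent characters} Let $\rho^\vee$ be the contragredient of $\rho$ and $\D\rho$ its irreducible Alvis--Curtis dual. Put
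\[
b_\rho=N-a_\rho-A_\rho,\qquad s_\rho=2N-2A_\rho,\qquad e_\nu(\rho)=2\nu N-C_\nu(\rho),\qquad e_0(\rho)=0 .
\]
For a character of a Levi subgroup, $N$ is replaced by $N_I$. Since $\Deg\D\rho$ is the reciprocal of $\Deg\rho$, we have $b_{\D\rho}=-b_\rho$. For integers $m\ge1$ and $0\le\nu\le\frac12$,
\begin{equation}\label{esym}
e_\nu(\D\rho)=e_\nu(\rho)-2\nu b_\rho,\qquad e_{m\pm\nu}(\rho)=ms_\rho\pm e_\nu(\rho).
\end{equation}
Let $r_\alpha(\rho)$ be the order of vanishing of the polynomial $|G|/\Deg\rho$ at $e^{2\pi i\alpha}$. For $0<\nu\le\frac12$ put $m_\nu(\rho)=\sum_{-\nu<\alpha<\nu}r_\alpha(\rho)$.

We shall use the following known facts.

\begin{itemize}
\item[(a)] $\Hc^i(\X(y))=0$ for $y\in W$ and $i<\ell(y)$ \cite[\S3.3]{DMR}. Hence, if $\rho$ occurs for $y$ but for no shorter element, its parts in $\Hc^\bullet(\X(y))$, $\mathrm H^\bullet(\X(y))$ and $\mathrm{IH}^\bullet(\overline\X(y))$ agree and have degree and weight $\ell(y)$.

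\item[(b)] (\cite{Lu84}, \cite[\S3.3]{DMR}.) Let $\delta$ be the order of $\phi$ and $\beta$ a positive braid. The eigenvalues of $F^\delta$ on the $\rho$-part of $\Hc^\bullet(\X(\beta))$ lie in $\omega_\rho q^{\delta\mathbb Z}$, where $\omega_\rho$ depends only on the Harish-Chandra series of $\rho$. Moreover
\[
\sum_{i,j}(-1)^i\big\langle\rho,\mathrm{gr}_j\Hc^i(\X(\beta))\big\rangle\,v^j=\sum_E\langle\rho,R_E\rangle\,E_v(T_\beta\phi).
\]
Here $E$ runs over the $\phi$-stable irreducible characters of $W$, each with a chosen extension; $R_E$ is the almost character; and $E_v$ is the character of the Hecke algebra with parameter $v^2$. If $\langle\rho,R_E\rangle\ne0$, then $T_{\bpi}$ acts on $E_v$ by $v^{2(N+b_\rho)}$.

\item[(c)] (\cite[Theorems 3.2 and 5.24]{BMM}.) The $d$-cuspidal pairs $(\L,\chi)$ with $\langle\rho,\mathrm R_\L^\G\chi\rangle\neq0$ form one conjugacy class. For such a pair, $\Deg\rho$ and $\Deg\chi$ vanish to the same order at the primitive $d$-th roots of unity.
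\end{itemize}

\head{2}{Rotations} Let $\nu=k/d\in[0,\frac12]$ and $t=\cos2\pi\nu$. A \emph{rotation of slope $\nu$} is a pair $(x,g)$ with $x\in V^+$ and $g=w\phi\in W\phi$, such that
\[
(g+g^{-1})x=2tx\qquad\text{and}\qquad g(I)=I,\quad\text{where } I=J(x).
\]
Its Levi subgroup is $\L=(\L_I,\dot wF)$, with finite group $L$. The group $W_I$ fixes the span of $x$ and $gx$, and it is the stabiliser of an eigenvector of $g$ for $e^{2\pi i\nu}$. So $\L$ is $d$-split. Every $d$-split Levi subgroup arises in this way: take the real part of a generic eigenvector in its centre.

The circle through $x$ and $gx$ crosses $2(N-N_I)$ walls in one turn, and an arc of angle at most $\pi$ crosses each wall at most once. Therefore (compare \cite{HN,DM3})
\begin{equation}\label{per}
\ell(w)=2\nu(N-N_I),\qquad(\mathbf w\phi)^d=(\bpi/\bpi_I)^k\phi^d .
\end{equation}

Let $\Y=\{hU_I\mid h^{-1}F(h)\in U_I\dot wF(U_I)\}$, so that $\X(I,\mathbf wF)=\Y/L$. Define
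\[
R_!=\Rgc(\Y)\langle\ell(w)\rangle\otimes_L-,\qquad R_*=\Rg(\Y)\langle\ell(w)\rangle\otimes_L-,
\]
and let $\sR$ be the right adjoint of $R_*$. Poincar\'e duality gives $R_!\chi=(R_*\chi^\vee)^\vee$ and $\sR M=(\Rgc(\Y)\langle\ell(w)\rangle\otimes M)^G$.

If $(x_1,g_1)$ is a rotation of slope $\nu$ for $\L$, then $(x+\epsilon x_1,g_1)$ is one for $\G$ when $\epsilon>0$ is small. The corresponding functors compose. We refer to this as \emph{transitivity}.

\head{3}{The Hecke category} Let $\mathcal B$ be the flag variety and $\cH=D^b_\G(\mathcal B\times\mathcal B)$, with convolution written as a product. Let $\Delta_w$ and $\nabla_w$ be the two extensions of $\qlb\langle\ell(w)\rangle$ from the orbit $w$. The inverse of $\Delta_w$ is $\nabla_{w^{-1}}$, and $\Delta_\beta$ is defined for every braid $\beta$. Put
\[
\Phi(\cK)=\Rg\big(\mathcal B,\cK(B,FB)\big),\qquad\Phi_\rho=\Hom_G(\rho,\Phi).
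\]
The objects supported on $W_I$ form the Hecke category $\cH_I$ of $\L$. For a rotation and $\gamma\in\cH_I$, projecting to $\X(I,\mathbf wF)$ gives
\begin{equation}\label{ind}
\Phi(\gamma\Delta_w)=R_!\Phi^\L(\gamma),\qquad\Phi(\gamma\nabla_w)=R_*\Phi^\L(\gamma).
\end{equation}
By \cite[Theorem B]{BDR}, whose proof applies to every $\cK\in\cH$ because it compares the representing objects,
\begin{equation}\label{twist}
\Phi_\rho(\Delta_{\bpi}\cK)\simeq\Phi_\rho(\cK)[-s_\rho].
\end{equation}

For a $G$-module $M$, let $\cF_M$ be the local system on $\G$ with fibre $M$ at $1$ which is equivariant for $F$-conjugation. For a connected unipotent subgroup $U$ and a complex $\cG$ on $\G$, let $\Av_U\cG$ be the complex with stalks $\Rgc(Uh,\cG)\langle2\dim U\rangle$. The complex $\Av_{U_I}\cF_M$ is also equivariant under $F(U_I)$ on the right, and $U_I\backslash U_I\dot wF(U_I)$ is an affine space of dimension $\ell(w)$. Hence
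\begin{equation}\label{stalk}
\sR M=(\Av_{U_I}\cF_M)_{\dot w}\langle-\ell(w)\rangle .
\end{equation}
Let $\cF_I(\cK)$ be the complex on $\G$ whose stalk at $h$ is $\Rg(\{B\subset P_I\},\cK(B,hFB))$. Thus $\cF_S(\cK)=\cF_{\Phi(\cK)}$. The next lemma is the usual Mackey filtration (compare \cite{Lu04}).

\begin{lem}\label{mackey}
The complex $\Av_{U_I}\cF_{\Phi(\cK)}$ has a filtration with graded pieces $\cF_I(\Delta_{v^{-1}}\cK\Delta_{\phi(v)})$, where $v$ runs over the elements minimal in $vW_I$. Hence $\sR\Phi(\cK)$ has a filtration with pieces $\Phi^\L(\cK_v)$, where $\cK_v\in\cH_I$ is defined by
\[
\cK_v\Delta_w=(\Delta_{v^{-1}}\cK\Delta_{\phi(v)})|_{W_Iw}.
\]
\end{lem}

\begin{proof}
We have to integrate $\cK(u^{-1}B,hFB)$ over $(u,B)\in U_I\times\mathcal B$. Stratify by the relative position $v^{-1}$ of $B_1=(B\cap P_I)U_I$ and $B$. For fixed $B_1$, the possible $B$ form a single $U_I$-orbit, which is an affine space of dimension $\ell(v)$. So $B$ and $u^{-1}B$ range over this orbit independently, and we obtain the stated convolution. The second assertion follows from \eqref{stalk}.
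\end{proof}

\section{Disjointness of the cohomology}\label{disj}

In this section and the next, $0<\nu=k/d\le\frac12$, and all rotations have slope $\nu$.

\begin{thm}\label{thmdisj}
For any rotation and any unipotent $\chi$ and $\rho$, the character $\rho$ occurs in at most one degree $i(\rho,\chi)$ of $R_!\chi$. If $\chi$ is $d$-cuspidal, this degree depends only on $\rho$ and $\nu$.
\end{thm}

\begin{lem}\label{bruhat}
The object $\Delta_v\Delta_u$ is an iterated extension of one copy of $\Delta_{vu}$ and of shifts of objects $\Delta_z$ with $z>vu$. The same holds with $\nabla$ in place of $\Delta$. The objects $\nabla_v\Delta_u$ and $\Delta_v\nabla_u$ are iterated extensions of one copy of $\Delta_{vu}$ and of shifts of objects $\Delta_z$ with $z<vu$.
\end{lem}

\begin{proof}
Write $u=su'$ with $u'<u$. If $vs>v$, then $\Delta_v\Delta_s=\Delta_{vs}$. Otherwise $\Delta_v\Delta_s$ is an extension of $\Delta_{vs}$ and of shifts of $\Delta_v$, and $vu'>vu$ because $v\alpha_s<0<u'^{-1}\alpha_s$. The first assertion follows by induction, and the second by duality. The third follows from $\nabla_v\Delta_u=\nabla_v\nabla_{uw_0}\Delta_{w_0}$ and $\nabla_z\Delta_{w_0}=\Delta_{zw_0}$. The last is symmetric.
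\end{proof}

Consider two rotations $(x,g)$ and $(y,g')$, with primed notation for the second. Let $\gamma\in\cH_I$. We apply Lemma \ref{mackey} to the second rotation and to $\cK=\gamma\nabla_w$. For $v$ minimal in $vW_{I'}$, the vector $\xi=v^{-1}x$ is dominant for $I'$. Put $K=I'\cap\xi^\perp$.

\begin{lem}\label{pieces}
Assume that $\cK_v\ne0$.
\begin{itemize}
\item[\rm(i)] There is a rotation $(\xi,u_0g')$ for $\L'$ such that $\cK_v\in\cH_K\nabla_{u_0}$.
\item[\rm(ii)] If $K=I'$ and $N_I\le N_{I'}$, then $v(I')=I$, $v^{-1}gv=g'$, and $\cK_v$ is the transport of $\gamma$ by $v^{-1}$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that $\cK_v$ has a non-zero costalk at $u_1\in W_{I'}$, and put $h=u_1g'$. Since $\nabla_{u_1}\Delta_{w_{I'}}=\Delta_{u_1w_{I'}}$, the stalk of $\cK_v\Delta_{w_{I'}}$ at $u_1w_{I'}$ is non-zero. With $\tilde v=vw_{I'}$ and $u=u_1w_{I'}w'$, this means that
\[
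\Hom^\bullet(\Delta_{v^{-1}}\gamma\nabla_w\Delta_{\phi(\tilde v)},\nabla_u)\ne0 .
\]
Write $\gamma\nabla_w=\nabla_w\gamma'$ with $\gamma'\in\cH_{\phi(I)}$. The space above equals each of
\[
\Hom^\bullet(\gamma\nabla_w\Delta_{\phi(\tilde v)},\nabla_v\nabla_u)\qquad\text{and}\qquad\Hom^\bullet(\Delta_{v^{-1}}\nabla_w\gamma',\nabla_u\nabla_{\phi(\tilde v)^{-1}}).
\]
By Lemma \ref{bruhat}, the first gives $vu\le az$ with $a\in W_I$ and $z\le w\phi(\tilde v)$. The second gives $u\phi(\tilde v)^{-1}\le z'a'$ with $a'\in W_{\phi(I)}$ and $z'\le v^{-1}w$. Apply the inverses of the first inequalities to $x$, and the second ones to $\phi x$. Setting $c_\pm=h^{\pm1}\xi-v^{-1}g^{\pm1}x$, we obtain
\[
w_{I'}c_-\in Q^+,\qquad c_+\in Q^+ .
\]

In particular $\langle c_\pm,y\rangle\ge0$. On the other hand $\langle c_++c_-,y\rangle=0$, because $(h+h^{-1})y=2ty$ and $(g+g^{-1})x=2tx$. So $c_+$ and $-c_-$ are non-negative combinations of $I'$, and therefore $\langle c_+,\xi\rangle\ge0\ge\langle c_-,\xi\rangle$. Both of these numbers equal $\langle h\xi,\xi\rangle-t|x|^2$, so both vanish and $c_\pm$ lie in the span of $K$. That span is orthogonal to $v^{-1}g^{\pm1}x$, a vector of the same length as $h^{\pm1}\xi$. Hence $c_\pm=0$.

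Thus $h$ agrees with $v^{-1}gv$ on the span of $\xi$ and $v^{-1}gx$. This determines the coset $W_Kh$ and shows that $h$ normalises $W_K$. If $u_0g'$ is the element of this coset which stabilises $K$, then $(\xi,u_0g')$ is a rotation and the costalks of $\cK_v$ are supported on $W_Ku_0$. This proves (i).

In case (ii) we have $vW_{I'}v^{-1}\subset W_I$, hence $v(I')=I$. The element $v^{-1}gvg'^{-1}$ of $W$ fixes $\xi$ and stabilises $I'$, so it is trivial. As $\gamma$ can be moved across $\Delta_{v^{-1}}$, we may assume that $\gamma=\Delta_1$. For $u\in W_{I'}w'$, the stalk of $\Delta_{v^{-1}}\nabla_w\Delta_{\phi(v)}$ at $u$ is computed by $\Hom^\bullet(\nabla_w\Delta_{\phi(v)},\nabla_v\nabla_u)$. Now $w\phi(v)=vw'$ is the minimal element of the coset $W_Ivw'$, which contains $vu$. By Lemma \ref{bruhat}, this space vanishes unless $u=w'$, in which case it is $\Hom^\bullet(\Delta_{vw'},\nabla_{vw'})$. So $\cK_v=\Delta_1$.
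\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdisj}]
By duality we may work with $R_*$. Call a unipotent character \emph{cuspidal} if it does not occur in the image of $R_*$ for any rotation whose Levi subgroup is proper.

Let $\chi'$ be a cuspidal character of $L'$, and let $(\L,\chi)$ be conjugate to $(\L',\chi')$. By \eqref{ind} and Lemmas \ref{mackey} and \ref{pieces}, the graded space
\[
\Hom_G^\bullet\big(R'_*\chi',R_*\Phi^\L(\gamma)\big)
\]
is a subquotient of $\bigoplus_v\Phi^\L_{v\chi'}(\gamma)$, where $v(I')=I$ and $vg'v^{-1}=g$. The characters $v\chi'$ form an orbit under a group of diagram automorphisms commuting with $g$, and $\chi$ is one of them.

Take $\gamma=\Delta_z$, with $z\in W_I$ of minimal length such that a member of this orbit occurs in $\Phi^\L(\Delta_z)$. After applying a diagram automorphism to $z$, we may assume that $\chi$ occurs. By (a), all members of the orbit occur in degree $0$ only. Hence $\Hom^\bullet_G(R'_*\chi',R_*\chi)$ is concentrated in degree $0$.

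Taking the two pairs equal gives the first assertion for cuspidal $\chi$, and transitivity extends it to every $\chi$. So nothing cancels in Lusztig induction, and cuspidal means $d$-cuspidal. The second assertion now follows from (c) and the previous paragraph.
\end{proof}

We can therefore define the \emph{defect} of $\rho$ by
\[
\varepsilon_\nu(\rho)=i(\rho,\chi)-e_\nu(\rho)+e_\nu(\chi),
\]
using any $d$-cuspidal $\chi$ such that $\rho$ occurs in $R_!\chi$. By transitivity, for an arbitrary $\chi$ such that $\rho$ occurs in $R_!\chi$,
\begin{equation}\label{defect}
i(\rho,\chi)=e_\nu(\rho)-e_\nu(\chi)+\varepsilon_\nu(\rho)-\varepsilon_\nu(\chi).
\end{equation}
In view of \eqref{per} and Poincar\'e duality, the main theorem for $\nu\le\frac12$ is the statement that all defects vanish.

\begin{lem}\label{count}
If $\rho$ occurs in $R_!\chi$, then $r_\nu(\rho)=r_\nu(\chi)$ and
\[
m_\nu(\rho)-m_\nu(\chi)=e_\nu(\rho)+e_\nu(\D\rho)-e_\nu(\chi)-e_\nu(\D\chi).
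\]
\end{lem}

\begin{proof}
Let $\zeta=e^{2\pi i\nu}$. By (c) and transitivity, $\Deg\rho$ and $\Deg\chi$ have the same order at $\zeta$. So it suffices to show that $|G|/|L|$ has order $0$ at $\zeta$ and has $2\nu(N-N_I)$ roots $e^{2\pi i\alpha}$ with $|\alpha|<\nu$.

Write $|G|=X^N\prod_j(X^{d_j}-e^{2\pi i\sigma_j})$. The family $(d_j,\sigma_j)$ is stable under $\sigma\mapsto-\sigma$ modulo $\mathbb Z$. The number of roots of $|G|$ in our arc is therefore
\[
\sum_j\big(2\lceil d_j\nu-\sigma_j\rceil+2\sigma_j-1\big)=2\nu(N+\dim V)+\sum_j\psi(d_j\nu-\sigma_j),
\]
where $\psi(s)=2\lceil s\rceil-2s-1$ has period $1$. It remains to see that the multiset of the $d_j\nu-\sigma_j$ modulo $\mathbb Z$ is the same for $\G$ and for $\L$.

Let $z$ be a $\zeta$-eigenvector of $g$ with stabiliser $W_I$. The map $V_{\mathbb C}/W_I\to V_{\mathbb C}/W$ is \'etale at $z$ and commutes with $\zeta g^{-1}$, which fixes $z$. This automorphism acts linearly on both affine spaces, and its eigenvalues are the exponentials of the two multisets. Comparing tangent spaces at $z$ finishes the proof.
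\end{proof}

\section{Weights and Koszul duality}\label{kos}

\begin{prop}\label{weight}
The $\rho$-part of $R_!\chi$ is pure of weight $2\nu(b_\rho-b_\chi)$.
\end{prop}

\begin{proof}
By transitivity we may assume that $\chi$ is $d$-cuspidal. Let $f_{\chi}(v)$ be the weight polynomial of the $\rho$-part of $R_!\chi$. The characters $\chi_1$ of $L$ with $f_{\chi_1}\ne0$ are conjugate to $\chi$, and $i(\rho,\chi_1)$ is the same for all of them. By \eqref{ind} and (b), for $y\in W_I$,
\[
\pm v^{\ell(w)}\sum_{\chi_1,E'}f_{\chi_1}(v)\langle\chi_1,R_{E'}\rangle E'_v(T_yg)=\sum_E\langle\rho,R_E\rangle E_v(T_yT_w\phi).
\]
On a $g$-stable isotypic component $E'_v\otimes\Hom(E'_v,E_v)$, the operator $T_w\phi$ has the form $g\otimes\theta$. By \eqref{per}, a power of $\theta$ is the scalar given by the corresponding power of $(T_{\bpi}/T_{\bpi_I})^\nu$. So if $E'$ lies in the family of a conjugate of $\chi$, the trace of $\theta$ is a constant multiple of $v^{\ell(w)+2\nu(b_\rho-b_\chi)}$.

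The twisted characters $E'_v$ are linearly independent. Compare their coefficients, multiply by $R_{E'}(1)$, and sum over $E'$. We find that $\sum_{\chi_1}\chi_1(1)f_{\chi_1}(v)$ is a multiple of $v^{2\nu(b_\rho-b_\chi)}$. All coefficients are non-negative, so the same holds for $f_\chi$.
\end{proof}

For the rest of this section, $\G$ is adjoint and $F$ permutes its simple factors transitively. Choose a diagram automorphism $\tau$ with $\tau^2=1$ and $\tau\phi\tau^{-1}=\phi^{-1}$. If $\G$ is simple and not of type ${}^3D_4$, take $\tau=1$. Let $\dagger$ be the reversal of words followed by $\tau$. For $y\in W$, the elements $y\phi$ and $y^\dagger\phi$ are $W$-conjugate. Indeed, this reduces to a simple group, where it follows from the rationality of the characters of $W\langle\phi\rangle$ or, for ${}^3D_4$, from a comparison of characteristic polynomials.

\begin{thm}\label{koszul}
Let $\beta$ be a positive braid and $\rho^*=\D\rho^\vee$. Then for all $n$,
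\[
\dim\mathrm H^n\big(\Phi_{\rho^*}(\Delta_{\beta^\dagger})\big)=\sum_j\dim\mathrm{gr}_j\mathrm H^{n+j}\big(\Phi_\rho(\Delta_\beta)\big).
\]
\end{thm}

This is the trace of the Koszul duality of \cite{BY}. The link between tilting sheaves and Alvis--Curtis duals of intersection cohomology appears, at the level of characters, in \cite{DuMa,E2}.

Let $\cS$ be the additive monoidal category of Bott--Samelson bimodules over the completed symmetric algebra $R$ of $V\otimes\qlb$. Let $\mathcal C_\beta$ be the Rouquier complex of $\beta$, that is, the product of the complexes $B_s\to R$. We use three known results.

\begin{itemize}
\item Up to completion, $\cS$ is the category of Bott--Samelson complexes in $\cH$, with $\Hom^\bullet$ as morphisms (Soergel; see \cite[\S3]{BY}). Here $F_*$ acts through $q^{-1}\phi$, its action on the second equivariant cohomology group of a point.

\item The free-monodromic unipotent Hecke category is monoidally equivalent to the category of complexes over $\cS$. The objects of $\cS$ correspond to tilting sheaves, and $\mathcal C_\beta$ to the standard object of $\beta$ (\cite{BY,BR}; see also \cite[\S1.1]{E3}). Here $F_*$ acts through $q\phi$, its action on the fundamental group of the torus.

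\item For each of these two Hecke categories, the categorical trace of $F$ is the derived category of unipotent $G$-modules. The universal trace functor sends the standard object of $\beta$ to $\Rgc(\X(\beta))[\ell(\beta)]$ (\cite[Theorem 1.3.1]{E1}, \cite{Zhu,GRV}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{koszul}]
For an automorphism $\sigma$ of $\cS$, a \emph{$\sigma$-trace} is a linear functor $\Theta$ from $\cS$ to vector spaces, with natural isomorphisms $\Theta(AB)\simeq\Theta(B\sigma(A))$ that are compatible with triple products. The total cohomology of $\Phi_\rho$ is a $q^{-1}\phi$-trace, which we denote by $\Theta_\rho$. Let $\Psi_\rho$ be the $\rho$-part of the universal trace on the monodromic category. Tilting sheaves have both standard and costandard filtrations, so by (a) the values of $\Psi_\rho$ on $\cS$ lie in degree $0$. Thus $\Psi_\rho$ is a $q\phi$-trace.

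\emph{The $\Theta_\rho$ are simple and pairwise non-isomorphic.} By the trace theorem for $\cH$, the complex $\mathrm R\!\Hom_G(\Phi A,\Phi B)$ is the Hochschild homology of $\cH$ with coefficients in $(M,M')\mapsto\mathrm R\!\Hom(MA,B\,F_*M')$. Take $A$ and $B$ in $\cS$, and use the bar complex built on the Bott--Samelson complexes. Between such complexes $\Hom^i$ is pure of weight $i$, so the $n$-th piece of the bar filtration has weight $i+n$ in degree $i$. But $\Hom^i_G(\Phi A,\Phi B)$ is pure of weight $i$, so only $n=0$ contributes. Hence every $G$-linear map between the cohomologies of $\Phi A$ and $\Phi B$ is generated by morphisms of $\cS$ and cyclicity isomorphisms. This proves the claim.

\emph{Comparison.} Exchanging the left and right actions and applying $\tau$ extends $\dagger$ to $\cS$. Then $\Theta_\rho\circ\dagger$ is a simple $q\phi$-trace. It extends to complexes, and so factors through the universal trace. Since the category of $G$-modules is semisimple, $\Theta_\rho\circ\dagger\simeq\Psi_{\rho'}$ for some $\rho'$.

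Evaluate on $\mathcal C_{\beta^\dagger}$. The complex $\Theta_\rho(\mathcal C_\beta)$ is the first page of the weight spectral sequence for the normal crossings compactification of $\X(\beta)$, and this sequence degenerates at the second page. We obtain the formula of the theorem, with $\rho'$ in place of $\rho^*$.

\emph{Identification of $\rho'$.} A unipotent character is determined by its multiplicities in the Deligne--Lusztig characters $R_y$, by its eigenvalue $\omega$ and, for the principal series of $E_7$ and $E_8$, by its Hecke algebra module (\cite[\S6]{DM1}, \cite[\S4.5]{GM}). We check these three invariants.

By (b), the weights on the $\rho$-part of the $\Hc^\bullet(\X(y))$ have constant parity. Taking Euler characteristics therefore gives
\begin{equation}\label{unif}
\langle\rho',R_{y^\dagger}\rangle=\pm(-1)^{\ell(y)}\langle\rho,R_y\rangle ,
\end{equation}
with a sign independent of $y$. So $\rho'$ and $\rho^*$ have the same uniform projection up to sign, and the sign is $+$ because degrees are positive.

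Applying the cyclicity isomorphism $\delta$ times to a Bott--Samelson bimodule gives an automorphism of any trace. On $\Theta_\rho$ and on $\Psi_{\rho'}$ it is the action of $F^\delta$, up to powers of $q^\delta$ on the standard pieces. The operation $\dagger$ inverts it. So $\omega_{\rho'}=\omega_\rho^{-1}=\omega_{\rho^*}$ modulo $q^{\delta\mathbb Z}$.

Finally, in types $E_7$ and $E_8$ consider the maps $B_s\to R$ and $R\to B_s$. For $\Theta_\rho$, the image of the first is the $T_s$-eigenspace of trivial type in $\Theta_\rho(R)$, and the kernel of the second is the eigenspace of sign type. For $\Psi_{\rho'}$ the two types are exchanged, as one reads off from the cohomology of $\X(s)$ in semisimple rank one. So the two Hecke algebra modules differ by the involution which induces $\D$. Characters of the principal series are self-dual, so we conclude that $\rho'=\rho^*$.
\end{proof}

\begin{cor}\label{sym}
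We have $\varepsilon_\nu(\rho)=\varepsilon_\nu(\D\rho^\vee)$.
\end{cor}

\begin{proof}
Choose a rotation $(x,g)$ and $y\in W_I$ such that $\rho$ occurs in $\Phi(\Delta_{yw})$, with $N_I$ minimal and then $\ell(y)$ minimal. Let $\chi$ be such that $\rho$ occurs in $R_!\chi$; it is $d$-cuspidal. By (a), \eqref{ind} and Proposition \ref{weight}, $\rho$ occurs in $\Phi(\Delta_{yw})$ only in degree $i(\rho,\chi)$ and weight $2\nu(b_\rho-b_\chi)$.

We have $(yw)^\dagger=y'w^\dagger$, where $w^\dagger$ belongs to the rotation obtained by applying $\tau\phi$ to $(x,g^{-1})$, and $y'$ is an element of length $\ell(y)$ in the Weyl group of its Levi subgroup $\L'$. By Theorem \ref{koszul}, this choice is minimal for $\rho^*$. If $\chi'$ is a corresponding $d$-cuspidal character, the same theorem and \eqref{esym} give
\[
i(\rho^*,\chi')=i(\rho,\chi)-2\nu(b_\rho-b_\chi)=e_\nu(\rho^*)-e_\nu(\D\chi)+\varepsilon_\nu(\rho).
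\]
It remains to see that $\Deg\chi'$ is proportional to $\Deg\D\chi$. Apply \eqref{unif} to all the elements $yw$ with $y\in W_I$. The tori attached to $yw$ and $(yw)^\dagger$ have the same order, so ${}^*\mathrm R^\G_{\L'}\rho^*$ and the dual of ${}^*\mathrm R^\G_\L\rho$ have the same generic degree up to sign. By (c) and Theorem \ref{thmdisj}, these degrees are non-zero multiples of $\Deg\chi'$ and $\Deg\D\chi$ respectively.
\end{proof}

\section{Decomposition of the building}\label{build}

\head{1}{A family of functors} Let $\fX$ be the set of pairs $p=(x,P)$, where $x\in V^+$ and $P$ lies in the variety $\mathcal P_{J(x)}$ of parabolic subgroups of type $J(x)$. We view it as a quotient of $V^+\times\mathcal B$, with the product of the real and Zariski topologies. Put $Fp=(\phi x,FP)$. If $P$ and $P'$ have relative position $z$, put $\langle(x,P),(x',P')\rangle=\langle x,zx'\rangle$. The function $\langle p,Fp\rangle$ is upper semicontinuous.

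A subset $Z\subset\fX$ is \emph{tame} if it is locally closed and $G$-stable, and if its fibres $Z_x$ are constant on the parts of a finite semialgebraic partition of $V^+$.

Let $\omega_J$ be the local cohomology complex of $\qlb\langle2\dim\G\rangle$ on $\mathcal P_J\times\G$ with support in $\{(P,u)\mid u\in U_P\}$. For $J\subset J'$, the inverse image of the support of $\omega_{J'}$ is contained in that of $\omega_J$. Using functorial resolutions, the $\omega_J$ therefore form a strictly commutative diagram. For a $G$-module $M$, let $\mathcal A_J$ be the direct image with compact support of $\omega_J\otimes\cF_M$ on $\mathcal P_J$. Its stalk at $P$ is
\[
\mathcal A_P=\Rgc(U_P,\cF_M)\langle2\dim U_P\rangle ,
\]
and for $P\subset P'$ the transition map $\mathcal A_{P'}\to\mathcal A_P$ is the Gysin map. We shall use the following criterion twice.
\begin{itemize}
\item[$(*)$] The Gysin map is an isomorphism if some connected unipotent group acts on $U_P$, compatibly with the coefficient sheaf, and induces a transitive action with connected stabilisers on $U_P/U_{P'}$.
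\end{itemize}
Indeed, the direct image of the coefficient sheaf on the affine space $U_P/U_{P'}$ is then constant.

If $Z$ is closed and tame, the complexes $\Rg(Z_x,\mathcal A_{J(x)})$ are the stalks of a constructible complex on $V^+$, whose generisation maps are pull-back followed by the Gysin map. Let $\cE(Z)$ be its cohomology with compact support. We extend $\cE$ to all tame subsets by taking cones, so that the usual excision triangles hold. Each $\cE(Z)$ is a functor of $M$, with values in complexes of $G$-modules. Put
\[
\cE_t=\cE\big(\{p\mid\langle p,Fp\rangle\ge t\langle p,p\rangle\}\big).
\]
By constructibility and continuity, $\cE_{t'}\simeq\cE_t$ for $t'$ slightly smaller than $t$. We write $\cE_{t+}$ for the value of $\cE_{t'}$ when $t'$ is slightly larger than $t$.

\head{2}{The jumps} Let $t=\cos2\pi\nu$ with $0<\nu\le\frac12$. For $I\subset S$ and $g\in W\phi$ stabilising $I$, let $\Sigma_{I,g}$ be the set of non-zero $x\in V^+$ such that $(g+g^{-1})x=2tx$ and such that, for small $s>0$, the point $x+s(gx-tx)$ lies in the open face of $V^+$ of type $I$. If this set is non-empty, then $(I,g)$ comes from a rotation, and so defines $\L$, $R_!$ and $\sR$.

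\begin{thm}\label{jump}
There is a distinguished triangle
\[
\Rgc(V^+\smallsetminus0,\cJ)\longrightarrow\cE_t\longrightarrow\cE_{t+}\rightsquigarrow
\]
in which $\cJ$ is a conic constructible complex with stalks
\[
\cJ_x\simeq\bigoplus_{(I,g)\,:\,x\in\Sigma_{I,g}}R_!\circ\cE^\L_{t+}\circ\sR .
\]
\end{thm}

\begin{proof}
\textbf{Step (1): localisation.} Let $f(p)=\langle p,Fp\rangle-t\langle p,p\rangle$. For $Z$ tame and bounded, put $\cJ(Z)=\cE(Z\cap\{0\le f<\epsilon\})$, with $\epsilon>0$ small.

The closed set $\{(p,s)\mid f(p)\ge s\}$ defines a constructible complex on $V^+\times\mathbb R$. Let $\cJ$ be the fibre of the map from its restriction to $s=0$ to its nearby cycles on the side $s>0$. Then $\cJ$ is conic, and $\cJ_x$ is the value of $\cJ(-)$ on the inverse image of a small closed ball around $x$. On the unit sphere, the condition $f\ge\epsilon$ defines $\cE_{t+\epsilon}$. This gives the triangle, by proper base change. It also shows that $\cJ_0\simeq\cE_{t+}$.

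Fix $x$ of norm $1$ and put $J=J(x)$. A point $(x',Q)$ with $x'$ near $x$ determines a parabolic subgroup $P\supset Q$ of type $J$. The relative position of $P$ and $FP$ is a double coset $\Omega=W_JgW_J$ in $W\phi$; let $\fX_\Omega$ be the corresponding subset. Only the $\Omega$ with $\langle x,gx\rangle=t$ contribute to $\cJ_x$, and they are pairwise incomparable in the Bruhat order. So $\cJ_x=\bigoplus_\Omega\cJ_{x,\Omega}$.

\smallskip\noindent\textbf{Step (2): the case of a rotation.} Assume that $\Omega=W_Ig$, where $(x,g)$ is a rotation. This is always the case if $t=-1$. Write $P=hP_I$ with $hU_I\in\Y$. Through $h$, the subgroups $Q\subset P$ correspond to parabolic subgroups $Q_\L$ of $\L$. Writing $x'=x+\xi$, we identify $\fX_\Omega$ near $x$ with $\Y\times_L\fX^\L$ near the origin.

Since $g'+g'^{-1}-2t$ kills $x$ for every $g'\in\Omega$, the function $f$ becomes the function $f^\L$. By equivariance of $\cF_M$, the complex $\mathcal A_Q$ becomes the complex $\mathcal A^\L_{Q_\L}$ attached to $(\Av_{U_I}\cF_M)_{\dot w}$, compatibly with Gysin maps. By \eqref{stalk} and the K\"unneth formula,
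\[
\cJ_{x,\Omega}\simeq R_!\circ\cJ_0^\L\circ\sR\simeq R_!\circ\cE_{t+}^\L\circ\sR .
\]

\smallskip\noindent\textbf{Step (3): moving towards $FP$.} Assume now that $t>-1$, and let $\Omega$ be arbitrary. For $g\in\Omega$ put
\[
\eta(g)=gx-tx,\qquad A_g=g+g^{-1}-2t,\qquad f_g(x')=\tfrac12\langle A_gx',x'\rangle .
\]
The vectors $\eta(g)$ are non-zero and form one $W_J$-orbit. Let $\eta_1$ be the one which is dominant for $J$. The derivative of $f_g$ in the direction $\eta(g)$ is $\langle A_g\eta(g),x'\rangle$. It vanishes identically if $A_gx=0$. Otherwise its value at $x'=x$ is $\frac12|A_gx|^2>0$. So, near $x$,
\begin{equation}\label{mono}
f_g\text{ is non-decreasing along }\eta(g),\text{ and strictly increasing unless }A_gx=0 .
\end{equation}

Let $p'=(x',Q)\in\fX_\Omega$, and let $g$ be the relative position of $B$ and $FB$ for a Borel subgroup $B\subset Q$. Then $f(p')=f_g(x')$. The $W_{J(x')}$-orbit of $\eta(g)$ depends only on $p'$: it records the relative position of $Q$ and $FP$. Let $\eta(p')$ be its element dominant for $J(x')$. For $0<\kappa\ll c\ll1$ put
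\[
Z^s=\{p'\in\fX_\Omega\ :\ |x'-x-s\eta(p')|\le\kappa\},\qquad Z=\bigcup_{0\le s\le c}Z^s .
\]
These sets are closed in $\fX_\Omega$, because $\langle x',\eta(p')\rangle$ is upper semicontinuous. The sets $Z$ and the balls around $x$ are mutually cofinal. By constructibility $\cJ(-)$ is eventually constant on both families, so $\cJ(Z)\simeq\cJ_{x,\Omega}$. We claim that
\begin{equation}\label{acyc}
\cJ(Z\smallsetminus Z^c)=0 .
\end{equation}

Cut $\fX_\Omega$ into pieces according to $\eta=\eta(p')$ and $K=J(x')\cap\eta^\perp$. On the boundary of a piece, either $\eta$ is higher in the dominance order, or $\eta$ is the same and $K$ is larger. So the pieces are the strata of a filtration by closed subsets.

On the piece $(\eta,K)$, the subgroup $Q^+=(Q\cap FP)U_Q$ has type $K$ and determines $Q$. This identifies the piece with $\Sigma\times X$, where $X$ is the variety of the possible $Q^+$ and $\Sigma$ is the part near $x$ of
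\[
\{x'\in V^+\cap K^\perp\mid\langle\alpha,x'\rangle>0\text{ for all }\alpha\in S\smallsetminus K\text{ with }\langle\alpha,\eta\rangle\le0\}.
\]
We have $U_{Q^+}=U_Q(Q\cap U_{FP})$. The group $U_P\cap F^{-1}(Q)$ acts on $U_{Q^+}$ by $F$-conjugation. It is transitive on $U_{Q^+}/U_Q$, with stabiliser $U_P\cap F^{-1}(U_Q)$. By $(*)$, the map $\mathcal A_Q\to\mathcal A_{Q^+}$ is an isomorphism. So the coefficients are constant in the direction of $\Sigma$.

Now stratify $X$ by the relative position $g$ of $Q^+$ and $FQ^+$. We have $\eta(g)=\eta$. On each stratum $X_g$, the conditions defining $(Z\smallsetminus Z^c)\cap\{0\le f<\epsilon\}$ involve $x'$ only. The contribution of this stratum is therefore $\Rgc(\Sigma')\otimes\Rgc(X_g,\mathcal A_K)$ for some $\Sigma'\subset\Sigma$.

Consider a line directed by $\eta$. The condition of lying in $Z\smallsetminus Z^c$ cuts out a bounded interval $[a,a+c)$, or nothing. The inequalities defining $\Sigma$ give closed lower bounds and open upper bounds. By \eqref{mono}, so do the inequalities $0\le f_g<\epsilon$. Hence $\Sigma'$ meets each such line in a half-open interval or not at all, and $\Rgc(\Sigma')=0$. This proves \eqref{acyc}.

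\smallskip\noindent\textbf{Step (4): conclusion.} We now have $\cJ_{x,\Omega}\simeq\cJ(Z^c)$. Since $\kappa\ll c$, the set $Z^c$ consists of the points over a small ball around $x_1=x+c\eta_1$ for which $\eta(p')=\eta_1$. So $\cJ(Z^c)$ is the sum of the $\cJ_{x_1,\Omega_1}$ over the double cosets $\Omega_1\subset\Omega$ whose elements satisfy $\eta(g)=\eta_1$ and $f_g(x_1)=0$.

By \eqref{mono}, these conditions mean that $g^{\pm1}x=tx\pm\eta_1$. If there is no such $g$, then $\cJ_{x,\Omega}=0$. Otherwise these elements form a single coset of $W_I$, where $I=J(x_1)$, since $W_I$ is the pointwise stabiliser of the plane spanned by $x$ and $\eta_1$. They normalise $W_I$, so exactly one of them, say $g$, stabilises $I$. Then $x\in\Sigma_{I,g}$, and Step (2) applies to the rotation $(x_1,g)$. Conversely, every $(I,g)$ with $x\in\Sigma_{I,g}$ arises in this way, from $\Omega=W_JgW_J$.
\end{proof}

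\head{3}{The two ends} The relation between the Springer sheaves and the full twist in (ii) below is closely related to \cite{BT}.

\begin{prop}\label{ends}
Let $\rho$ and $\rho'$ be unipotent characters.
\begin{itemize}
\item[\rm(i)] $\cE_1\rho\simeq\D\rho[-r_0(\rho)]$, of weight $0$.
\item[\rm(ii)] Assume that $\G$ is semisimple of rank $r$. If $\rho'$ occurs in $\cE_{-1}\rho$, then it lies in the family of $\rho$ and occurs in degree $r+s_{\rho'}$ only.
\item[\rm(iii)] For $t=\cos2\pi\nu$ with $0<\nu\le\frac12$, we have $\cE^\G_{t+}\rho\simeq\cE^{\G_{\rm ad}}_{t+}\rho\,[-n]$, where $n$ is the number of eigenvalues $e^{2\pi i\alpha}$ of $\phi$ on $V^W$ with $|\alpha|<\nu$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The relevant subset is $\{p=Fp\}$. So $\cE_1M$ is the complex formed by the modules $\mathrm{Ind}_{P^F}^GM^{U_P^F}$, whose cohomology is computed in \cite{DL}.

(ii) Take $M=\Phi(\cK)$. Then $\mathcal A_P$ is the integral of $\cK(u^{-1}B,FB)$ over $(u,B)\in U_P\times\mathcal B$, shifted by $\langle 2\dim U_P\rangle$. Filter $\fX\times\mathcal B$ by the relative position $v$ of $B$ and the Borel subgroup $B_1=(P\cap B)U_P$. On a stratum, the Gysin map from $U_P$ to $U_{B_1}$ is an isomorphism, by $(*)$ applied to left translation by $U_B\cap P$. So the coefficients are constant along the real cell
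\[
\{x\in V^+\mid vs>v\text{ for all }s\in J(x)\}.
\]
This cell has a factor $[0,\infty)$ unless $v=w_0$, in which case it is the open chamber. Only $v=w_0$ contributes, and we obtain
\[
\cE_{-1}\Phi(\cK)\simeq\Phi(\Delta_{w_0}\Delta_{w_0}\cK)[-r].
\]

Let $y$ be of minimal length such that $\rho$ occurs in $\Phi(\Delta_y)$. By (a), $\rho$ is a summand in degree $0$ of both $\Phi(\Delta_y)$ and $\Phi(\nabla_y)$. These complexes lie in degrees $\ge0$ and $\le0$ respectively. By \eqref{twist}, $\rho'$ can occur in $\cE_{-1}\rho$ only in degree $r+s_{\rho'}$.

Let $n_\rho\ge0$ be its multiplicity. Euler characteristics give $\sum_\rho n_\rho\langle\rho,R_z\rangle=\langle\rho',R_z\rangle$ for all $z\in W$. The part of the regular character which lies in a given family is a uniform function. Pairing with it shows that $n_\rho=0$ outside the family of $\rho'$.

(iii) Take $t'$ slightly larger than $t$. The function $f$ attached to $t'$ is the sum of the one for $\G_{\rm ad}$ and of a non-degenerate quadratic form on $V^W$, whose positive part $V_1$ has dimension $n$. The set $\{f\ge0\}$ contains the closed subset $\{f^{\rm ad}\ge0\}\times V_1$. The fibres of the complement over $\fX^{\G_{\rm ad}}$ have no cohomology with compact support.
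\end{proof}

\section{Cohomology over \texorpdfstring{$\qlb$}{Ql}}\label{coh}

\begin{thm}\label{main}
Let $0<\nu\le\frac12$ and $t=\cos2\pi\nu$. For every unipotent character $\rho$:
\begin{itemize}
\item[\rm(A)] $\varepsilon_\nu(\rho)=0$ if $\nu$ is rational;
\item[\rm(B)] $\cE_{t+}\rho\simeq\D\rho[-m_\nu(\rho)]$, of weight $0$.
\end{itemize}
\end{thm}

\begin{proof}
We argue by induction on the semisimple rank. By Proposition \ref{ends}(iii), we may assume that $\G$ is adjoint, of rank $r>0$. The Levi subgroups in Theorem \ref{jump} are then proper.

If $\G$ is a product of two non-trivial $F$-stable factors, (A) follows by induction from the K\"unneth formula. Otherwise Corollary \ref{sym} applies. In both cases
\begin{equation}\label{e1}
\varepsilon_\nu(\rho^\vee)=\varepsilon_\nu(\D\rho).
\end{equation}

We also have
\begin{equation}\label{e2}
\varepsilon_{1/2}(\rho)+\varepsilon_{1/2}(\rho^\vee)=0 .
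\end{equation}
Indeed, for slope $\frac12$ we have $w=w_Iw_0$, hence $\Delta_{\bpi}\gamma\nabla_w=\Delta_{\bpi_I}\gamma\Delta_w$ for $\gamma\in\cH_I$. Take $\L$ minimal for $\rho$, and apply \eqref{ind} and \eqref{twist}. This gives $i(\rho,\chi)+i(\rho^\vee,\chi^\vee)=s_\rho-s_\chi$. Now \eqref{e2} follows, since $2e_{1/2}=s$ by \eqref{esym}.

\smallskip\noindent\textbf{Step (1): size of the jumps.} Fix $\rho$ and $\rho'$. Let $P_t$ and $P_{t+}$ be the multiplicity complexes of $\rho'$ in $\cE_t\rho$ and $\cE_{t+}\rho$. Theorem \ref{jump} gives triangles
\[
\mathcal W_\nu\longrightarrow P_t\longrightarrow P_{t+}\rightsquigarrow\qquad(t=\cos2\pi\nu),
\]
with $\mathcal W_\nu=0$ for all but finitely many $\nu$.

By induction, a contribution to a stalk of $\cJ$ comes from a character $\chi$ in $\sR\rho$, placed in degree $i(\rho^\vee,\chi^\vee)$. It is sent to $\D\chi[-m_\nu(\chi)]$, and then to $\rho'$ in degree $i(\rho',\D\chi)$. By \eqref{esym}, \eqref{defect}, Lemma \ref{count} and Proposition \ref{weight}, all the stalks have weight $2\nu(b_\rho+b_{\rho'})$ and lie in the single degree
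\[
c_\nu=\tfrac12\big(m_\nu(\rho)+m_\nu(\rho')\big)+\nu(b_\rho+b_{\rho'})+\varepsilon_\nu(\rho^\vee)+\varepsilon_\nu(\rho').
\]
They vanish unless $r_\nu(\rho)=r_\nu(\rho')$. Moreover, the $e^{2\pi i\nu}$-eigenspace of $g$ on $I^\perp$ has dimension at most $r_\nu(\chi)=r_\nu(\rho)$, because $\Deg\chi$ divides the order polynomial of the derived group of $\L$. So the support is a cone of real dimension at most $2r_\nu(\rho)$, from which the origin has been removed. Hence
\begin{equation}\label{ampl}
\mathcal W_\nu\text{ lies in degrees }c_\nu+1,\ldots,c_\nu+2r_\nu(\rho).
\end{equation}

For $\nu<\frac12$, the set $\Sigma_{I,g}$ meets each plane spanned by some $x$ and $gx$, with $(g+g^{-1})x=2tx$, in a half-open sector or not at all. So its Euler characteristic with compact support vanishes, and therefore
\begin{equation}\label{euler}
\mathcal W_\nu\text{ has Euler characteristic }0\qquad(\nu<\tfrac12).
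\end{equation}

\smallskip\noindent\textbf{Step (2): the case $b_\rho+b_{\rho'}\ne0$.} Here $P_1=0$, and the $\mathcal W_\nu$ have distinct weights. So each $\mathcal W_\nu$ is a weight component of $P_{-1}$, which lies in a single degree by Proposition \ref{ends}(ii). By \eqref{euler}, $\mathcal W_\nu=0$ for $\nu<\frac12$. Hence $P_{t+}=0$ for all $t\geq-1$.

\smallskip
From now on $b_\rho+b_{\rho'}=0$. Put $\mu=\frac12\big(m_{1/2}(\rho)+m_{1/2}(\rho')\big)$. If $P_{-1}\ne0$, then $\rho$ and $\rho'$ lie in the same family, so $b_\rho=0$. Its degree is then
\begin{equation}\label{top}
r+N-(A_\rho-a_\rho)=m_{1/2}(\rho)+r_{1/2}(\rho),
\end{equation}
which is the number of non-zero roots of $|G|/\Deg\rho$; the same holds for $\rho'$. Together with \eqref{ampl}, this shows that
\begin{equation}\label{low}
P_{-1+}\text{ lies in degrees }\ge\mu\quad\text{if }\ \varepsilon_{1/2}(\rho^\vee)+\varepsilon_{1/2}(\rho')\ge0 .
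\end{equation}

Let $\nu_1<\dots<\nu_n$ be the elements of $(0,\frac12)$ with $r_\nu(\rho)>0$. Put $M_0=P_1$ and $M_j=P_{\cos2\pi\nu_j}$, so that $M_n=P_{-1+}$. For a complex $M$ let
\[
E_k(M)=\sum_{i\le k}(-1)^i\dim\mathrm H^i(M).
\]
By \eqref{ampl} and \eqref{euler}, we have $E_k(M_j)=E_k(M_{j-1})$ unless $k$ lies in the interval
\[
T_j=[c_{\nu_j},\,c_{\nu_j}+2r_{\nu_j}(\rho)-1].
\]
If the two values differ for $k=c_{\nu_j}$, then $M_{j-1}$ has cohomology in that degree.

\smallskip\noindent\textbf{Step (3): the case $\rho'=\D\rho$.} By \eqref{e1}, $c_\nu=m_\nu(\rho)+2\varepsilon_\nu(\rho^\vee)$. Assume first that $\varepsilon_{1/2}(\rho^\vee)\ge0$.

We have $E_k(M_0)\ne0$ for all $k\ge r_0(\rho)$, whereas $E_k(M_n)=0$ for $k<\mu$ by \eqref{low}. So the $T_j$ cover the integers from $r_0(\rho)$ to $\mu-1$. Since
\[
\mu=r_0(\rho)+\sum_j2r_{\nu_j}(\rho),
\]
they form a partition of this range. Consequently, for $k\in T_j$, the number $E_k$ changes at step $j$, and it changes to $0$.

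Suppose that $M_{j-1}$ is one-dimensional and lies in degree $m_{\nu_j}(\rho)$; this holds for $j=1$. Taking $k=c_{\nu_j}$ forces $c_{\nu_j}=m_{\nu_j}(\rho)$, that is, $\varepsilon_{\nu_j}(\rho^\vee)=0$. The values of the $E_k(M_j)$ then show that $M_j$ is one-dimensional and lies in degree $m_{\nu_j}(\rho)+2r_{\nu_j}(\rho)$. So the induction on $j$ continues, and $P_{-1+}$ is one-dimensional in degree $\mu$.

If $r_{1/2}(\rho)>0$, then $P_{-1}$ has no cohomology in degree $\mu$, by \eqref{top}. So $\mathcal W_{1/2}$ has cohomology in degree $\mu+1$. By \eqref{ampl} we get $c_{1/2}\le\mu$, hence $\varepsilon_{1/2}(\rho^\vee)=0$.

When $r_\nu(\rho)=0$, the character $\rho^\vee$ is $d$-cuspidal and its defect is $0$ by definition. Finally, by \eqref{e2}, our assumption holds for one of $\rho$ and $\rho^\vee$. We have just shown that $\varepsilon_{1/2}$ then vanishes on both, so the assumption holds for both. This proves (A), and the part of (B) which concerns $\D\rho$.

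\smallskip\noindent\textbf{Step (4): the case $\rho'\ne\D\rho$.} All defects are now known to vanish. Discard the $\nu_j$ with $r_{\nu_j}(\rho')\ne r_{\nu_j}(\rho)$, since they give $\mathcal W_{\nu_j}=0$. The remaining $T_j$ are disjoint and lie below $\mu$. So each $E_k$ changes at most once, and only if $k<\mu$. For such $k$ it starts at $0$, and it ends at $0$ by \eqref{low}. Hence all the $M_j$ vanish, which completes the proof of (B).
\end{proof}

\begin{proof}[Proof of the main theorem]
For $\nu\le\frac12$, take $\mathbf b=\mathbf w$ for a rotation of slope $\nu$, and apply \eqref{per}, Theorem \ref{thmdisj}, \eqref{defect} and Theorem \ref{main}(A).

Otherwise write $\nu=m\pm\nu_0$ with $m\ge1$ and $0\le\nu_0\le\frac12$, and take a rotation of slope $\nu_0$. For $\nu_0=0$ we have $w=1$, and $R_!=R_*$ is Harish-Chandra induction. According to the sign, put
\[
\mathbf b=(\bpi/\bpi_I)^m\,\mathbf w\qquad\text{or}\qquad\mathbf b=(\bpi/\bpi_I)^m\,(\mathbf w^{\rm rev})^{-1},
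\]
and $R=R_!$ or $R=R_*$. The braid $\mathbf b$ is positive, and it is periodic of slope $\nu$ by \eqref{per}. Let $R_{\mathbf b}$ be the analogue of $R_!$ for the covering of $\X(I,\mathbf bF)$ defined in \cite{DM3}, so that $\Phi(\gamma\Delta_{\mathbf b})=R_{\mathbf b}\Phi^\L(\gamma)$.

We first check that $R_{\mathbf b}$ and $R_!$ have the same Euler characteristic on unipotent characters. As in \eqref{stalk}, the analogue of $\sR M$ for $\mathbf b$ is the stalk at $\dot w$ of an iterated average of $\cF_M$. The averages are taken under unipotent radicals of parabolic subgroups with Levi complement $\L_I$. The sequence for $\mathbf b$ is obtained from the one for $\mathbf w$ by inserting round trips $\Av_U\Av_{U'}$, each applied to a $U$-equivariant complex $\cG$.

By Lemma \ref{mackey}, $\cG$ lies in the thick subcategory generated by the complexes $\cF_I(\cK)$, or by their analogues for $U$. On these complexes $\Av_U$ acts as convolution of $\cK$ with a standard object. The average $\Av^*_{U'}$ defined with the ordinary direct image acts as convolution with the inverse costandard object. So the adjunction map $\Av_U\Av^*_{U'}\cG\to\cG$ is an isomorphism. By the equivariant form of Laumon's theorem \cite{IZ}, direct images with and without compact support agree on Grothendieck groups of $L$-equivariant sheaves. Hence $\Av_U\Av_{U'}\cG$ and $\cG$ have the same class, as required.

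Let $M_{\rho,\chi}$ and $M'_{\rho,\chi}$ be the multiplicity complexes of $\rho$ in $R\chi$ and in $R_{\mathbf b}\chi$. The first lies in the single degree $\pm(e_{\nu_0}(\rho)-e_{\nu_0}(\chi))$, so $\dim M'_{\rho,\chi}\ge\dim M_{\rho,\chi}$. The product $\Delta_{\bpi_I}^m\gamma\Delta_{\mathbf b}$ equals $\Delta_{\bpi}^m\gamma\Delta_w$ or $\Delta_{\bpi}^m\gamma\nabla_w$. By \eqref{twist}, for all $\gamma\in\cH_I$,
\[
\bigoplus_\chi M'_{\rho,\chi}\otimes\Phi^\L_\chi(\gamma)[-ms_\chi]\simeq\bigoplus_\chi M_{\rho,\chi}\otimes\Phi_\chi^\L(\gamma)[-ms_\rho].
\]
Comparing total dimensions shows that $\dim M'_{\rho,\chi}=\dim M_{\rho,\chi}$ for all $\chi$.

If $\chi$ is $d$-cuspidal and $M_{\rho,\chi}\neq0$, only conjugates of $\chi$ contribute to these sums. Choose $\gamma$ as in the proof of Theorem \ref{thmdisj}, so that they occur in degree $0$ only. By \eqref{esym}, $M'_{\rho,\chi}$ then lies in degree $e_\nu(\rho)-e_\nu(\chi)$. The functors $R_{\mathbf b}$ are transitive, so the same holds for every $\chi$.

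Finally $\X(I,\mathbf bF)$ is smooth of dimension $2\nu(N-N_I)$. Poincar\'e duality turns this degree into $C_\nu(\rho)-C_\nu(\chi)$.
\end{proof}

\end{document}
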